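\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[alphabetic]{amsrefs}

\numberwithin{equation}{section}
\newtheorem*{theorem-no-num}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cA{\mathscr{A}} \newcommand\cB{\mathscr{B}}
\newcommand\cE{\mathscr{E}} \newcommand\cF{\mathscr{F}}
\newcommand\cG{\mathscr{G}} \newcommand\cL{\mathscr{L}}
\newcommand\cN{\mathscr{N}} \newcommand\cO{\mathscr{O}}
\newcommand\cT{\mathscr{T}} \newcommand\cW{\mathscr{W}}
\newcommand\bA{\mathbb{A}} \newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}} \newcommand\ZZ{\mathbb{Z}}
\newcommand\gm{\mathbb{G}_{\mathrm m}}
\newcommand\MW{\operatorname{MW}^{\mathrm{ur}}}
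\newcommand\Lie{\operatorname{Lie}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Nm{\operatorname{Nm}}
\newcommand\mumin{\mu_{\min}}

\begin{document}
\title[Mordell--Weil groups in unramified towers]{Mordell--Weil groups in unramified towers over very general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lefschetz theorem for sections of abelian schemes which holds simultaneously on all unramified covers of a very general curve of large degree, and on all covers with few branch points. We deduce that a very general elliptic surface over $\PP^1$ of positive geometric genus has rank zero in every tower unramified outside the singular fibres. We also obtain rank zero for the universal abelian variety in every unramified tower over a very general complete intersection curve of large degree in a Siegel modular variety.
\end{abstract}
\maketitle

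\section*{Introduction}
Let $A$ be an abelian variety with no isotrivial factor over the function field $K$ of a complex curve, and let $K\subset K_1\subset K_2\subset\cdots$ be a tower of finite extensions unramified outside a finite set of places. Each group $A(K_i)$ is finitely generated, and it is an open problem whether the ranks stay bounded. For elliptic curves this question is discussed by Ellenberg in \cite{Ell}, following work of Silverman (\cite{Sil}). In positive characteristic the answer is negative (\cite{Ulm-rank}).

The positive results in characteristic zero that we know of concern special towers or special families. Stiller and Fastenberg treated certain elliptic curves in Kummer towers (\cites{Sti,Fas}), and Ellenberg gave criteria for towers whose Galois group is a $p$-adic Lie group. Ulmer proved that a very general elliptic surface with section over $\PP^1$ with $p_g\geq 2$ has rank zero over every cover of genus zero (\cite{Ulm}). For the universal families over modular curves and Shimura varieties there are the finiteness theorems of Shioda, Silverberg, and Mok and To (\cites{Shi,Sbg,MT}).

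In this paper we study the problem for very general curves in the base of an arbitrary abelian scheme with no isotrivial factor. We put no condition on the degrees, the genera or the Galois groups of the covers. We only bound the number of branch points at places of good reduction.

\subsection*{Main result}
Given an abelian scheme $\cA$ over a smooth complex variety $U$, let $\MW(\cA/U)$ be the direct limit of the groups of sections of $\cA$ over the pointed connected finite \'etale covers of $U$. If $U$ is a curve, this is the Mordell--Weil group over the maximal extension of $\CC(U)$ unramified on $U$.

\begin{theorem-no-num}
Let $\overline S\subset\PP^r$ be a normal projective variety of dimension $n\geq 2$, let $S\subset \overline S$ be a smooth dense open subset, and let $\cA\to S$ be an abelian scheme with no isotrivial factor. There are constants $c>0$ and $m_0$ with the following property.

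Let $B$ be the intersection of $\overline S$ with $n-1$ very general hypersurfaces of degree $m\geq m_0$, and set $B^\circ=B\cap S$. Then for every subset $T\subset B^\circ$ with $|T|\leq c\deg B$, restriction gives an isomorphism
\[ \MW(\cA/S)\simeq \MW(\cA/B^\circ\smallsetminus T). \]
\end{theorem-no-num}

The set $T$ is arbitrary and can be chosen after $B$. The bound on $|T|$ is optimal up to the value of $c$ (Remark \ref{rmk:optimal}). If $\overline S=\PP^n$, the same statement holds for very general rational curves of large degree, and $n=1$ is allowed.

The closest earlier results are the restriction theorems of Fakhruddin and of Graber and Starr (\cites{Fak,GS}, see also \cite{Qu}), which compare sections over $S$ with sections over a very general curve $B$. They need no hypothesis on isotrivial factors, but they give no information on the covers of $B$ that are not induced from $S$. The Theorem above says that these covers carry no new sections.

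\subsection*{Elliptic surfaces and Siegel modular varieties}
For elliptic surfaces the constants can be made explicit.

\begin{theorem-no-num}
Let $\chi\geq 2$, and let $a,b\in\CC[t]$ be polynomials of degrees $4\chi$ and $6\chi$ with algebraically independent coefficients. Then the field of definition over $\CC(t)$ of any point of infinite order of
\[ y^2=x^3+a(t)x+b(t) \]
is ramified over at least $\chi$ finite places of good reduction. In particular, the rank is zero in every tower unramified outside the places of bad reduction, the place $\infty$, and any $\chi-1$ further places.
\end{theorem-no-num}

The associated surface has $p_g=\chi-1$, so elliptic K3 surfaces are included. The statement fails for $\chi=1$, where the rank over $\CC(t)$ is already eight. Over $\CC(t)$ itself, the vanishing of the rank is classical for $\chi=2$ and is due to Cox for $\chi\geq3$ (\cite{Cox}).

A second application concerns the universal abelian variety of dimension $g\geq 2$. Over a very general complete intersection curve $B$ of large degree in a Siegel modular variety, it has only torsion sections on every cover with at most $c\deg B$ branch points (Corollary \ref{cor:siegel}).

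Our results do not settle the boundedness problem in general. They say nothing about special curves, such as those defined over number fields, or about towers with many branch points.

\subsection*{The method}
We differentiate a section along the deformations of $B$ that fix a given point of $S$. These deformations form a vector bundle on $B$ which is almost nef, whereas the Lie algebra of $\cA$ has very negative degree. A nonzero derivative must therefore have many poles, and these can only occur at ramification points lying over $S$.

The use of vertical vector fields on a universal family, and of the positivity of kernel bundles, is the variational method of Clemens, Ein and Voisin (\cites{Cle,Ein,Voi}). The idea of differentiating sections of abelian schemes goes back to Manin (\cite{Man}). The slope estimate that we need is deduced from two theorems of Flenner (\cite{Fle}).

\subsection*{Outline of the paper}
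In Section \ref{sec:curves} we introduce the families of curves that we use, and we treat the sections which are algebraic over the function field of $S$ (Proposition \ref{prop:descent}).

In Section \ref{sec:ram} we bound from below the ramification of all other sections (Theorem \ref{thm:inequality}).

In Section \ref{sec:lef} we prove the main Theorem (Theorem \ref{thm:lefschetz}) and apply it to Siegel modular varieties.

Section \ref{sec:ell} is devoted to elliptic surfaces (Theorem \ref{thm:elliptic}).

Appendix \ref{sec:kernel} contains the estimate on kernel bundles.

\subsection*{Notation and conventions}
Varieties are irreducible and defined over $\CC$. An abelian scheme over $S$ has \emph{no isotrivial factor} if no nonzero abelian subvariety of its geometric generic fibre is defined over $\CC$. We always assume that the relative dimension is positive.

We fix a countable algebraically closed subfield $k\subset\CC$ over which the given varieties and morphisms are defined. A point of a parameter space $P$ is \emph{very general} if it lies on no proper subvariety defined over $k$. Such a point gives an embedding $k(P)\subset\CC$.

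For a vector bundle $V$ on a smooth projective curve, $\mumin(V)$ is the least slope of a nonzero quotient bundle. It does not change under extension of the ground field, and if $V\to V'$ is generically surjective then $\mumin(V')\geq\mumin(V)$. In characteristic zero it is additive on tensor products, and pulling back along a cover of degree $\delta$ multiplies it by $\delta$ (\cite{HL}*{Chapter 3}).

\section{Very general curves and their covers}\label{sec:curves}
In this Section we fix the setting for the rest of the paper (Definition \ref{def:test}) and describe the three families of curves to which it applies (Remark \ref{rmk:examples}). We then show that a section with few branch points, if it is algebraic over the function field of $S$, comes from an \'etale cover of $S$.

\subsection{Families of test curves}
Let $S$ be a smooth variety and let $\cA\to S$ be an abelian scheme with no isotrivial factor. Set $F=k(S)$ and let $A$ be the generic fibre of $\cA$, an abelian variety over $F$. We will use freely that a rational section of an abelian scheme over a smooth variety is a morphism.

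\begin{definition}\label{def:test}
A \emph{family of test curves} on $S$ consists of a smooth projective family of connected curves $\cB\to P$ over a smooth variety, a dense open subset $\cB^\circ\subset\cB$, and a smooth morphism $e\colon\cB^\circ\to S$, all defined over $k$, such that:
\begin{enumerate}[\upshape (a)]
\item along every prime divisor of $\cB$ which dominates $P$ and does not meet $\cB^\circ$, some element of $F^*$ has a zero or a pole;
\item the morphism $\cB^\circ\times_P\cB^\circ\to S\times S$ is dominant, with geometrically irreducible generic fibre.
\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:examples}
We will use the following families.
\begin{enumerate}[\upshape (1)]
\item Let $S$ be open in a normal projective variety $\overline S\subset\PP^r$ of dimension $n\geq2$. Let $P$ be the space of $(n-1)$-tuples of forms of degree $m$ which cut out a smooth connected curve in the smooth locus of $\overline S$. We take the universal curve $\cB\subset P\times\overline S$, with $e$ the second projection and $\cB^\circ=e^{-1}(S)$.
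\item Let $S$ be open in $\overline S=\PP^n$, with $n\geq1$. Let $P$ be the space of $(n+1)$-tuples of binary forms of degree $m\geq 1$ with no common zero. We take $\cB=P\times\PP^1$, with $e$ the evaluation map and $\cB^\circ=e^{-1}(S)$.
\item Let $S\subset\bA^2$ be the complement of the curve $4a^3+27b^2=0$. Let $P$ be the space of pairs of polynomials of degrees at most $4\chi$ and $6\chi$, with $\chi\geq 1$. We take $\cB=P\times\PP^1$, and $\cB^\circ$ is the preimage of $S$ under the evaluation map $e\colon P\times\bA^1\to\bA^2$.
\end{enumerate}
In each case $e$ is smooth. Condition (a) holds for a divisor which maps to a proper subvariety of $\overline S$ or of $\bA^2$; in (3), the function $a$ has a pole along the remaining divisor $t=\infty$. In (1), the generic fibre in (b) is open in a linear space. In (2) and (3) it is open in a bundle of affine spaces over the space of pairs of distinct values of the parameter $t$.
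\end{remark}

From now on $B$ is a very general fibre of a family of test curves, $B^\circ=B\cap\cB^\circ$ and $K=\CC(B)$. We have inclusions
\[ F\subset k(\cB)\subset K. \]
Fix an algebraic closure $\overline K$ of $K$, and let $\overline F$ be the algebraic closure of $F$ inside it. We call a point of $A(\overline K)$ \emph{algebraic} if it belongs to $A(\overline F)$, and \emph{transcendental} otherwise.

\subsection{Covers induced from $S$}
The following is a form of Bertini's theorem.

\begin{lemma}\label{lm:bertini}
Let $S_1\to S$ be the normalization of $S$ in a finite extension $F_1$ of $F$, and let $D\subset S$ be its branch locus. Then $B_1=B^\circ\times_S S_1$ is a smooth irreducible curve, and $B_1\to B^\circ$ is branched exactly over $B^\circ\cap e^{-1}(D)$. Moreover, every element of $F_1\smallsetminus k$ is nonconstant on $B_1$.
\end{lemma}
\begin{proof}
The scheme $\cB_1=\cB^\circ\times_S S_1$ is smooth over $S_1$, hence normal. Its generic fibre over $P$ is then a normal curve in characteristic zero, so $B_1$ is smooth. A finite morphism in characteristic zero is unramified over a point if and only if the fibre is reduced. This gives the assertion on the branch locus.

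For the other assertions we can shrink $S$ and assume that $S_1\to S$ is \'etale. Then $\cB_1\times_P\cB_1$ is finite and \'etale over the variety $\cB^\circ\times_P\cB^\circ$, so each of its components dominates $S_1\times S_1$. By (b) the generic fibre over $S_1\times S_1$ is irreducible, hence so is $\cB_1\times_P\cB_1$. It follows that the generic fibre of $\cB_1\to P$ is geometrically irreducible.

Finally, if $u\in F_1$ is constant on $B_1$, its two pullbacks to $\cB_1\times_P\cB_1$ agree. They then agree on $S_1\times S_1$, so $u\in k$.
\end{proof}

Define
\begin{equation}\label{eq:nu}
\nu=\min_D\,\bigl|B^\circ\cap e^{-1}(D)\bigr|,
\end{equation}
where $D$ runs through the prime divisors of $S$ defined over $k$. As $e$ is smooth and $B$ is very general, the schemes $B^\circ\cap e^{-1}(D)$ are reduced.

\subsection{Descent of algebraic points}
If $q\colon C\to B$ is a finite morphism of smooth connected projective curves, we write $C^\circ=q^{-1}(B^\circ)$, and we regard $\CC(C)$ as a subfield of $\overline K$.

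\begin{proposition}\label{prop:descent}
Suppose that $q$ has fewer than $\nu$ branch points in $B^\circ$, and let $\sigma\in A(\CC(C))$ be algebraic. Then there are a connected finite \'etale cover $S_1\to S$ and an $S$-morphism $C^\circ\to S_1$ such that $\sigma$ is the pullback of a section of $\cA$ over $S_1$.
\end{proposition}
\begin{proof}
Let $S_1$ be the normalization of $S$ in $F(\sigma)$. The inclusion $F(\sigma)\subset\CC(C)$ gives a morphism $C^\circ\to S_1$, hence a finite morphism $C^\circ\to B_1$. The latter is surjective, because $B_1$ is irreducible by Lemma \ref{lm:bertini}. Thus $q$ is branched over every point of $B^\circ\cap e^{-1}(D)$, where $D$ is the branch locus of $S_1\to S$.

By the definition of $\nu$, the locus $D$ contains no divisor. By purity of the branch locus, $S_1\to S$ is \'etale. The point $\sigma\in A(F(\sigma))$ extends to a section over $S_1$.
\end{proof}

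\begin{lemma}\label{lm:injective}
For every finite subset $T\subset B^\circ$, the pullback homomorphism $\MW(\cA/S)\to\MW(\cA/B^\circ\smallsetminus T)$ is injective.
\end{lemma}
\begin{proof}
Every connected finite \'etale cover $S_1\to S$ is defined over $k$. By the Lang--N\'eron theorem (\cite{LN}), the group of complex sections of $\cA$ over $S_1$ is countable. Each section is therefore defined over $k$, since otherwise it would have uncountably many conjugates under $\operatorname{Aut}(\CC/k)$. The zero locus of a nonzero section is then a proper closed subset defined over $k$, and such a subset cannot contain the image of $B_1$.
\end{proof}

\section{Ramification of transcendental points}\label{sec:ram}
In this Section we show that the field of definition of a transcendental point is highly ramified over $B^\circ$ (Theorem \ref{thm:inequality}). Together with the results of the previous Section, this gives a numerical criterion for the Lefschetz property (Corollary \ref{cor:criterion}).

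\subsection{Two invariants}\label{sub:invariants}
Set $F'=F(A[3])$. This is the function field of a finite \'etale cover $S'\to S$. All the endomorphisms of $A_{\overline F}$ are defined over $F'$ (\cite{Sbg-hom}), so $A_{F'}$ is isogenous to a product $A_1\times\cdots\times A_\ell$ of geometrically simple abelian varieties. By Raynaud's criterion (\cite{SGA7}*{Expos\'e IX, Proposition 4.7}), the variety $A_{F'}$, and hence each $A_i$, has semiabelian reduction at every discrete valuation of $F'$ which is trivial on $k$.

Recall that a semiabelian scheme over a discrete valuation ring, with abelian generic fibre, is the identity component of the N\'eron model (\cite{BLR}*{\S7.4}). In particular, for the $A_i$ the formation of this identity component commutes with extensions of discrete valuation rings.

Let $C\to B$ be a cover of degree $\delta$ with $F'\subset\CC(C)$, and let $\cG_i\to C$ be the semiabelian scheme extending $A_i$. The \emph{height}
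\[ h_i=-\frac{1}{\delta}\deg\Lie(\cG_i) \]
does not depend on $C$. It is positive unless $\cG_i$ is isotrivial (\cite{FC}*{Chapter V, Proposition 2.2}). With $g_i=\dim A_i$, our first invariant is
\begin{equation}\label{eq:kappa}
\kappa=\min_i\frac{2h_i}{g_i(g_i+1)}.
\end{equation}

To define the second one, let $X$ be a smooth curve over a finitely generated extension of $k$. We write $\cT_X$ for the sheaf of $k$-derivations of $\cO_X$. It is a vector bundle: if $X$ is the generic fibre of a smooth family over a smooth $k$-variety, then $\cT_X$ is the restriction of the tangent bundle of the total space.

Let $B_0$ be the generic fibre of $\cB\to P$, a curve over $k(P)$. Let $M\subset\cT_{B_0}$ be the subbundle of derivations which vanish on $F$. Over $\cB^\circ$ it is the relative tangent bundle of $e$. We use the same letter for its base change to $B$, and we set
\begin{equation}\label{eq:mu}
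\mu=\max\{0,-\mumin(M)\}.
\end{equation}

\subsection{Vertical derivations on a cover}\label{sub:vertical}
Let $q\colon C\to B$ be a cover of degree $\delta$. Let $R$ be the part of its ramification divisor which is supported on $C^\circ$. In this and the next Subsection we assume that $F'\subset\CC(C)$. We fix one of the factors $A'=A_i$, of dimension $g$, and a transcendental point $\sigma\in A'(\CC(C))$.

Choose a finitely generated extension $E$ of $k(P)$ inside $\CC$ over which $C$, $q$, $\sigma$ and the inclusion $F'\subset\CC(C)$ are defined. We obtain a morphism $q\colon C_E\to B_E$ of curves over $E$. Let $L$ be the function field of $C_E$, and let $\cF\subset\cT_{C_E}$ be the subbundle of derivations which vanish on $F$. These derivations vanish on $F'$ as well, so the generic fibre of $\cF$ is $\Der_{F'}(L)$.

\begin{lemma}\label{lm:slope}
We have $\mumin(\cF)\geq-(\delta\mu+\deg R)$.
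\end{lemma}
\begin{proof}
Let $M'\subset\cT_{B_E}$ be the subbundle of derivations which vanish on $F$. There is an exact sequence
\[ 0\longrightarrow\Der_{k(P)}(E)\otimes_E\cO_{B_E}\longrightarrow M'\longrightarrow M\otimes_{k(P)}E\longrightarrow0, \]
hence $\mumin(M')\geq-\mu$. Derivations extend uniquely to finite field extensions, so $q^*M'$ and $\cF$ have the same generic fibre. It is enough to show that $q^*M'(-R)\subset\cF$.

Let $x$ be a closed point of $C_E$ with ramification index $\epsilon$ and image $y$. Let $w$ and $z$ be uniformizers at $x$ and $y$, and let $v\in M'_y$. The cokernel of
\[ \Omega_{\cO_y/k}\otimes\cO_x\longrightarrow\Omega_{\cO_x/k} \]
is $\Omega_{\cO_x/\cO_y}\simeq\cO_x/(w^{\epsilon-1})$. Therefore $w^{\epsilon-1}v$ preserves $\cO_x$. This proves the inclusion at the points of $C^\circ$.

Suppose now that $y$ lies outside $B^\circ$. By condition (a) there is $u\in F^*$ of the form $u=z^ju_0$, with $j\neq0$ and $u_0$ a unit at $y$. From
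\[ 0=\frac{v(u)}{u}=j\,\frac{v(z)}{z}+\frac{v(u_0)}{u_0} \]
we get $v(z)\in z\cO_y$. Thus $v$ is a logarithmic derivation. In characteristic zero we have
\[ \Omega_{\cO_y/k}(\log z)\otimes\cO_x\simeq\Omega_{\cO_x/k}(\log w), \]
so $v$ is logarithmic at $x$ too. In particular it preserves $\cO_x$, whatever the value of $\epsilon$.
\end{proof}

\subsection{The derivatives of a section}\label{sub:derivatives}
Let $\cG\to C_E$ be the semiabelian scheme extending $A'$, and set $\cL=\Lie(\cG)$. After replacing $\sigma$ with a positive multiple, which is still transcendental, we can assume that $\sigma$ extends to a section of $\cG$.

The generic fibre of $\cL$ is $\Lie(A')\otimes_{F'}L$. A derivation $v\in\Der_{F'}(L)$ acts on it by $\nabla_v=1\otimes v$. It also determines an element $\varphi(v)$ of this space, the derivative of $\sigma$ along $v$, by the rule
\[ \langle\eta,\varphi(v)\rangle=\langle\sigma^*\eta,v\rangle\qquad\text{for }\eta\in H^0(A',\Omega_{A'/F'}). \]
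Here $\sigma^*\eta$ belongs to $\Omega_{L/F'}$.

\begin{lemma}\label{lm:regular}
For every closed point $x\in C_E$ and every $v\in\cF_x$, we have $\nabla_v\cL_x\subset\cL_x$ and $\varphi(v)\in\cL_x$.
\end{lemma}
\begin{proof}
The ring $O=\cO_x\cap F'$ is either $F'$ or a discrete valuation ring. Let $\cN$ be the semiabelian scheme over $O$ with generic fibre $A'$. Then $\cN\otimes_O\cO_x$ is the restriction of $\cG$, so
\[ \cL_x=\Lie(\cN)\otimes_O\cO_x. \]
As $v$ is an $O$-derivation of $\cO_x$, the first assertion follows.

The section $\sigma$ is an $O$-morphism $\operatorname{Spec}\cO_x\to\cN$. If $\eta$ is an invariant differential on $\cN$, then $\sigma^*\eta$ lies in $\Omega_{\cO_x/O}$, and its value on $v$ lies in $\cO_x$. This proves the second assertion.
\end{proof}

We define an increasing sequence of $L$-subspaces of $\Lie(A')\otimes_{F'}L$. Let $W_0=0$ and let $W_1$ be the image of $\varphi$. For $j\geq1$, let $W_{j+1}$ be spanned by $W_j$ and by all the $\nabla_vW_j$.

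\begin{lemma}\label{lm:span}
We have $W_g=\Lie(A')\otimes_{F'}L$.
\end{lemma}
\begin{proof}
The sequence increases strictly until it becomes constant. Hence $W_g$ is stable under every $\nabla_v$.

Let $F_1$ be the algebraic closure of $F'$ in $L$. It is the common kernel of the derivations in $\Der_{F'}(L)$. Choose a basis of $\Lie(A')$, and take the basis of $W_g$ in reduced echelon form with respect to it. Applying $\nabla_v$ to one of its vectors gives an element of $W_g$ whose pivot coordinates all vanish, that is, zero. Thus $W_g$ is defined over $F_1$.

Suppose that $W_g$ is a proper subspace. Then it is annihilated by a nonzero invariant differential $\eta$ on $A'_{F_1}$. Since $W_1\subset W_g$, we have $\sigma^*\eta=0$ in $\Omega_{L/F_1}$.

Let $Z\subset A'_{F_1}$ be the closure of the image of $\sigma$. It is geometrically irreducible, because $F_1$ is algebraically closed in $L$. It has positive dimension, because $\sigma$ is transcendental. The extension $L/F_1(Z)$ is separable, so $\eta$ restricts to zero on the smooth locus of $Z$.

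As $A'$ is geometrically simple, the addition map $Z^j\to A'_{F_1}$ is surjective for large $j$. The pullback of $\eta$ along it is $\sum_i\mathrm{pr}_i^*\eta$, which is generically zero. This contradicts generic smoothness.
\end{proof}

\subsection{End of the estimate}
We can now compare the degree of $\cL$ with the slopes of $\cF$, as in the classical computation of the degree of a Wronskian.

\begin{theorem}\label{thm:inequality}
Let $q\colon C\to B$ be a cover of degree $\delta$, and let $R$ be the part of its ramification divisor supported on $C^\circ$. If $A(\CC(C))$ contains a transcendental point, then
\[ \frac{\deg R}{\delta}\geq\kappa-\mu. \]
\end{theorem}
\begin{proof}
The compositum of $\CC(C)$ and $F'$ is unramified over $C^\circ$. Passing to it does not change the ratio $\deg R/\delta$, so we can assume that $F'\subset\CC(C)$. An isogeny has finite fibres, hence the image of the given point in some factor $A'=A_i$ is transcendental. We are then in the setting of \ref{sub:vertical} and \ref{sub:derivatives}.

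Let $\cW_j\subset\cL$ be the subbundle with generic fibre $W_j$. By Lemma \ref{lm:regular}, the map $\varphi$ is a morphism $\cF\to\cW_1$, and for $j\geq1$ the operator $\nabla$ induces $\cO$-linear maps
\[ \cF\otimes(\cW_j/\cW_{j-1})\longrightarrow\cW_{j+1}/\cW_j. \]
All these maps are generically surjective. Composing them, we obtain generically surjective morphisms $\cF^{\otimes j}\to\cW_j/\cW_{j-1}$. If $r_j$ is the rank of the target, Lemma \ref{lm:slope} gives
\[ \deg(\cW_j/\cW_{j-1})\geq-j\,r_j\,(\delta\mu+\deg R). \]

By Lemma \ref{lm:span} we have $\cW_g=\cL$. The nonzero $r_j$ form an initial segment of the sequence and their sum is $g$, so $\sum_j jr_j\leq g(g+1)/2$. Summing over $j$, we find
\[ \delta h_i=-\deg\cL\leq\frac{g(g+1)}{2}\,(\delta\mu+\deg R). \]
The statement follows from the definition (\ref{eq:kappa}) of $\kappa$.
\end{proof}

\begin{corollary}\label{cor:criterion}
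Suppose that $\kappa>\mu$. Let $T\subset B^\circ$ be a subset with $|T|\leq\kappa-\mu$ and $|T|<\nu$. Then the pullback homomorphism
\[ \MW(\cA/S)\longrightarrow\MW(\cA/B^\circ\smallsetminus T) \]
is an isomorphism.
\end{corollary}
\begin{proof}
Injectivity is Lemma \ref{lm:injective}. Let $C\to B$ be a cover of degree $\delta$ which is \'etale over $B^\circ\smallsetminus T$. Then $\deg R\leq(\delta-1)|T|$, so $\deg R/\delta<\kappa-\mu$. By Theorem \ref{thm:inequality}, every point of $A(\CC(C))$ is algebraic. By Proposition \ref{prop:descent}, it comes from a connected finite \'etale cover of $S$, which we point by the image of the base point of $C$.
\end{proof}

\section{The Lefschetz theorem}\label{sec:lef}
In this Section we estimate $\kappa$, $\mu$ and $\nu$ for complete intersections and for rational curves, and we deduce the main Theorem (Theorem \ref{thm:lefschetz}). We then apply it to the universal abelian variety (Corollary \ref{cor:siegel}).

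\subsection{Preliminary results}
We consider the families (1) and (2) of Remark \ref{rmk:examples}. In both cases $e$ extends to a morphism $\cB\to\overline S$. Let $H$ be the hyperplane class and set $\deg B=\deg(e^*H|_B)$. This equals $m^{n-1}\deg\overline S$ in the first case and $m$ in the second. The image of $B$ avoids every closed subset of $\overline S$ of codimension at least two which is defined over $k$.

\begin{lemma}\label{lm:kappa}
There is a constant $c_1>0$, independent of $m$, such that $\kappa=c_1\deg B$.
\end{lemma}
\begin{proof}
Let $\pi\colon\overline S'\to\overline S$ be the normalization of $\overline S$ in $F'$. Choose a smooth open subset $U\subset\overline S$, defined over $k$ and with complement of codimension at least two, such that $\pi$ is flat over $U$ and each $A_i$ extends to a semiabelian scheme over $\pi^{-1}(U)$. Let $\lambda_i$ be the dual of the determinant of the Lie algebra of this semiabelian scheme.

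The curve $B$ maps to $U$, and $B'=B\times_U\pi^{-1}(U)$ is integral by Lemma \ref{lm:bertini} and flatness. Computing $h_i$ on the normalization of $B'$, we get
\[ h_i=\frac{\deg(\lambda_i|_{B'})}{\deg\pi}=\frac{\deg(\Nm_\pi\lambda_i|_B)}{\deg\pi}=\frac{\Nm_\pi\lambda_i\cdot H^{n-1}}{\deg\pi\cdot\deg\overline S}\,\deg B, \]
where the norm $\Nm_\pi\lambda_i$ is regarded as a Weil divisor class on $\overline S$.

It remains to see that $h_i>0$. Choose a polarization of $A_i$. The corresponding moduli map is nonconstant on $S'$, because $\cA$ has no isotrivial factor. By the last assertion of Lemma \ref{lm:bertini} it is nonconstant on $B'$, so $h_i>0$.
\end{proof}

\begin{lemma}\label{lm:munu}
We have $\nu\geq\deg B/\deg\overline S$, and $\mu/\deg B$ tends to zero as $m\to\infty$.
\end{lemma}
\begin{proof}
Let $D\subset S$ be a prime divisor defined over $k$, with closure $\overline D$. The image of $B$ avoids $\overline D\smallsetminus D$, and $B\cap e^{-1}(D)$ is reduced. Hence this set has $\deg\overline D\cdot\deg B/\deg\overline S$ elements, which gives the bound on $\nu$.

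For complete intersections, $\cB$ is open in the total space of the vector bundle $M_m^{\oplus(n-1)}$ on $\overline S$, where
\[ M_m=\ker\bigl(H^0(\PP^r,\cO(m))\otimes\cO_{\overline S}\longrightarrow\cO_{\overline S}(m)\bigr). \]
Thus $M=M_m^{\oplus(n-1)}|_B$, and the claim on $\mu$ is Proposition \ref{prop:kernel}.

For rational curves, the evaluation map
\[ H^0(\PP^1,\cO(m))^{\oplus(n+1)}\otimes\cO_B\longrightarrow e^*T_{\PP^n}|_B \]
is surjective. By the Euler sequence, its kernel is an extension of $\cO$ by a sum of copies of $\cO(-1)$. The bundle $M$ is an extension of $T_{\PP^1}$ by this kernel, so $\mu\leq1$.
\end{proof}

\subsection{Main result}
\begin{theorem}\label{thm:lefschetz}
Let $S$ be a smooth dense open subset of a normal projective variety $\overline S\subset\PP^r$ of dimension $n$, and let $\cA\to S$ be an abelian scheme with no isotrivial factor. Let $B$ be either
\begin{enumerate}[\upshape (1)]
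\item the intersection of $\overline S$ with $n-1$ very general hypersurfaces of degree $m$, if $n\geq2$; or
\item the projective line, mapped to $\overline S$ by a very general morphism of degree $m$, if $\overline S=\PP^n$ with $n\geq1$.
\end{enumerate}
There are constants $c>0$ and $m_0$, independent of $m$ and $B$, such that for $m\geq m_0$ and for every $T\subset B^\circ$ with $|T|\leq c\deg B$, pullback gives an isomorphism
\[ \MW(\cA/S)\simeq\MW(\cA/B^\circ\smallsetminus T). \]
\end{theorem}
\begin{proof}
Let $c_1$ be as in Lemma \ref{lm:kappa}. By Lemma \ref{lm:munu} we can choose $m_0$ such that $\mu\leq\frac12c_1\deg B$ for $m\geq m_0$. Set
\[ c=\frac12\min\Bigl\{c_1,\frac{1}{\deg\overline S}\Bigr\}. \]
Then $\kappa-\mu\geq c\deg B>0$ and $\nu>c\deg B$, so Corollary \ref{cor:criterion} applies.
\end{proof}

\begin{remark}\label{rmk:optimal}
The bound on $|T|$ has the right order of magnitude. The group $\MW(\cA/S)$ is countable, so the generic fibre of $\cA$ has a point over a finite extension of $\CC(S)$ whose field of definition is ramified along a nonempty divisor $D\subset S$. Enlarge $k$ so that this point is algebraic over $F$. By Lemma \ref{lm:bertini}, its field of definition over $K$ is branched, inside $B^\circ$, exactly over $T=B^\circ\cap e^{-1}(D)$. Hence the Theorem fails for this set $T$, whose cardinality is a constant multiple of $\deg B$.
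\end{remark}

\subsection{Siegel modular varieties}
Let $g\geq2$ and $N\geq3$. Let $S$ be the moduli space of principally polarized abelian varieties of dimension $g$ with a symplectic level $N$ structure, and let $\cA\to S$ be the universal family. Fix a projective embedding of the Satake compactification $\overline S$. Its boundary has codimension $g$, so a general complete intersection curve is contained in $S$.

\begin{corollary}\label{cor:siegel}
There are constants $c>0$ and $m_0$ with the following property. Let $B\subset S$ be cut out by very general hypersurfaces of degree $m\geq m_0$, and let $C\to B$ be a cover with at most $c\deg B$ branch points. Then every section of $\cA$ over $C$ is torsion.
\end{corollary}
\begin{proof}
By the congruence subgroup property for $\operatorname{Sp}_{2g}(\ZZ)$ (\cite{BMS}), every connected finite \'etale cover of $S$ is dominated by a moduli space of higher level. Over these spaces the universal family has only torsion sections (\cite{Sbg}). Thus $\MW(\cA/S)$ is a torsion group, and we conclude by Theorem \ref{thm:lefschetz}.
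\end{proof}

\section{Elliptic surfaces}\label{sec:ell}
In this Section we apply Corollary \ref{cor:criterion} to the family (3) of Remark \ref{rmk:examples}. Here $S\subset\bA^2$ is the complement of the curve $4a^3+27b^2=0$, and $\cE\to S$ is the elliptic curve $y^2=x^3+ax+b$. We first determine $\MW(\cE/S)$ and then compute the three invariants.

\subsection{Preliminary results}
\begin{lemma}\label{lm:shioda}
The group $\MW(\cE/S)$ is torsion.
\end{lemma}
\begin{proof}
Let $\sigma$ be a section over a connected finite \'etale cover $S_1\to S$. We can assume that $\cE$ has a level $3$ structure over $S_1$. The variety $S$ parametrizes elliptic curves with a nonzero invariant differential, so $S_1$ is a finite \'etale cover of a $\gm$-torsor over the modular curve $Y(3)$.

It follows that $S_1\to Y(3)$ is locally trivial in the analytic topology, and that its fibres are finite unions of copies of $\gm$. The connected components of the fibres are parametrized by a connected finite \'etale cover $Y_1\to Y(3)$.

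Every morphism from $\gm$ to an elliptic curve is constant. Hence $\sigma$ descends to a section of the universal elliptic curve over $Y_1$. This section is algebraic, since its image in the universal curve over $Y(3)$ is the image of $S_1$.

The curve $Y_1$ is the quotient of the upper half plane by a subgroup of finite index of $\operatorname{SL}_2(\ZZ)$ not containing $-1$. Shioda proved that the elliptic modular surface attached to any such subgroup has only finitely many sections (\cite{Shi}*{Theorem 5.1}). Therefore $\sigma$ is torsion.
\end{proof}

\begin{lemma}\label{lm:ell-invariants}
For the family (3) we have $\kappa=\chi$, $\mu\leq1$ and $\nu\geq4\chi$.
\end{lemma}
\begin{proof}
Let $(a(t),b(t))$ be a very general point of $P$. The associated elliptic surface has $12\chi$ nodal fibres and no other singular fibre, so its height is $\chi$. As $g=1$, we have $\kappa=\chi$.

The vector fields on $\cB=P\times\PP^1$ which are tangent to the first factor and vanish on $F$ give the subbundle
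\[ \ker\bigl(P\otimes\cO_B\longrightarrow\cO(4\chi)\oplus\cO(6\chi)\bigr)\simeq\cO(-1)^{\oplus10\chi} \]
of $M$, which has corank one. The vector field $(-a',-b',\partial_t)$ is regular on $\cB$ and vanishes on $F$, and it does not lie in this subbundle. Hence there is a generically surjective map $\cO(-1)^{\oplus10\chi}\oplus\cO\to M$, and $\mu\leq1$.

Let $D\subset S$ be a prime divisor defined over $k$, with irreducible equation $G(a,b)$. Give $a$ and $b$ the weights $4$ and $6$, and let $w\geq4$ be the weighted degree of $G$. The leading coefficients of $a(t)$ and $b(t)$ are algebraically independent over $k$, so $G(a(t),b(t))$ has degree $w\chi$. Its roots lie in $B^\circ$, because our curve avoids the finitely many points where the closure of $D$ meets $\bA^2\smallsetminus S$. They are simple, because $B^\circ\cap e^{-1}(D)$ is reduced. Thus $\nu\geq4\chi$.
\end{proof}

\subsection{Main result}
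\begin{theorem}\label{thm:elliptic}
Let $\chi\geq2$, and let $a,b\in\CC[t]$ be polynomials of degrees $4\chi$ and $6\chi$ whose coefficients are algebraically independent over $\mathbb Q$. Let $L$ be an algebraic extension of $\CC(t)$ which is ramified over at most $\chi-1$ points $t_0\in\CC$ with $4a(t_0)^3+27b(t_0)^2\neq0$. Then every $L$-rational point of the elliptic curve
\[ y^2=x^3+a(t)x+b(t) \]
is torsion.
\end{theorem}
\begin{proof}
We can take $k=\overline{\mathbb Q}$, so that $(a,b)$ is a very general point of $P$. Let $T$ be the set of points of $B^\circ$ over which $L$ is ramified. By Lemma \ref{lm:ell-invariants} we have $\kappa>\mu$, $|T|\leq\kappa-\mu$ and $|T|<\nu$. By Corollary \ref{cor:criterion} every $L$-rational point comes from $\MW(\cE/S)$, which is torsion by Lemma \ref{lm:shioda}.
\end{proof}

\begin{remark}
The point $(0,\sqrt{b(t)})$ is ramified over $6\chi$ places of good reduction. It has infinite order, because torsion points are unramified at such places. So the least number of finite places of good reduction over which a point of infinite order can ramify lies between $\chi$ and $6\chi$.
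\end{remark}

\appendix
\section{Kernel bundles on complete intersection curves}\label{sec:kernel}
Let $\overline S\subset\PP^r$ be a normal projective variety of dimension $n\geq2$. Set $V_m=H^0(\PP^r,\cO(m))$, and let $M_m$ be the kernel of $V_m\otimes\cO_{\overline S}\to\cO_{\overline S}(m)$. Its fibre at a point is the space of forms of degree $m$ which vanish there.

We use three facts on slope semistability in characteristic zero.
\begin{enumerate}[\upshape (1)]
\item The kernel $N_d$ of $H^0(\PP^n,\cO(d))\otimes\cO\to\cO(d)$ is semistable on $\PP^n$ (\cite{Fle}, \cite{HL}*{\S1.4}).
\item The pullback of a semistable vector bundle along a finite surjective morphism of normal projective varieties is semistable for the induced polarization (\cite{HL}*{Lemma 3.2.2}).
\item Given a semistable vector bundle on $\overline S$, for all large $m$ its restriction to the intersection of $n-1$ general divisors in $|\cO_{\overline S}(m)|$ is semistable (\cite{Fle}, \cite{HL}*{Theorem 7.1.1}).
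\end{enumerate}

\begin{proposition}\label{prop:kernel}
For every $\varepsilon>0$ there is $m_0$ such that, if $m\geq m_0$ and $B$ is the intersection of $\overline S$ with $n-1$ general hypersurfaces of degree $m$, then
\[ \mumin(M_m|_B)\geq-\varepsilon\deg B. \]
\end{proposition}
\begin{proof}
As $n\geq2$, we can fix $d\geq2$ such that
\[ \frac{d}{\binom{n+d}{n}-1}\leq\varepsilon. \]
A subspace $W\subset V_1$ of dimension $n+1$ with no base point on $\overline S$ defines a finite surjective morphism $p_W\colon\overline S\to\PP^n$. The inclusion $\operatorname{Sym}^dW\subset V_d$ induces a map $p_W^*N_d\to M_d$.

Fix a point $x\in\overline S$. The fibre of $M_d$ at $x$ is spanned by the products $l\,l'^{\,d-1}$, where $l,l'\in V_1$ and $l(x)=0$. It is still spanned by them if we restrict to a dense open set of pairs $(l,l')$. A general such pair cuts $\overline S$ in codimension two, so it is contained in a subspace $W$ as above. Hence there are finitely many subspaces $W_1,\dots,W_s$ such that
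\[ \bigoplus_{j=1}^sp_{W_j}^*N_d\longrightarrow M_d \]
is surjective at $x$, and so on a dense open subset of $\overline S$.

The ideal of a point is generated by linear forms, so the multiplication map $M_d\otimes V_{m-d}\to M_m$ is surjective for $m\geq d$. For general $B$ we obtain a generically surjective map
\[ \bigoplus_{j=1}^s\bigl(p_{W_j}^*N_d\bigr)|_B\otimes V_{m-d}\longrightarrow M_m|_B. \]

The bundles $p_{W_j}^*N_d$ are semistable by (1) and (2), and they do not depend on $m$. For large $m$ the map $V_m\to H^0(\overline S,\cO(m))$ is surjective, so by (3) their restrictions to $B$ are semistable. These restrictions have slope
\[ -\frac{d\,\deg B}{\binom{n+d}{n}-1}\geq-\varepsilon\deg B, \]
and the Proposition follows.
\end{proof}

\end{document}
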